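\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{lemma*}{Main Lemma}

\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\newcommand{\tr}{\mathrm{tr}}

\title{Forbidden induced subgraphs for bounded factorization norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The factorization norm $\gamma_2$ of a bipartite graph is the norm of its biadjacency matrix as a Schur multiplier. Three kinds of induced subgraphs are known to make this norm large: large half-graphs, $C_4$-free graphs of large minimum degree, and the bipartite complements of the latter. We prove that every graph of large norm contains one of the three. Together with a recent theorem of Beke et al., this characterizes by forbidden induced subgraphs the classes in which adjacency can be decided with a constant number of Equality queries. It also confirms a conjecture of Harms and Zamaraev~[SODA~'24]: bipartite graphs that exclude a half-graph, a tree, and the bipartite complement of a tree have constant randomized communication cost. The proof extends the branching recursion that Dreier, Gajarsk\'y, and Pilipczuk introduced to reverse first-order transductions.
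\end{abstract}

\section{Introduction}

Suppose that Alice and Bob each hold a vertex of a rooted forest and want to know whether their vertices are adjacent. Two tests of equality suffice, however large the forest is: each player compares their own vertex with the parent of the other one. More generally, let $G=(A,B,E)$ be a bipartite graph, and let Alice hold $u\in A$ and Bob hold $v\in B$. An \emph{Equality query} asks whether $f(u)=g(v)$, for functions $f,g$ of their choice. A class of bipartite graphs has \emph{constant Equality cost} if a bounded number of queries always decides adjacency. By hashing, such a class has public-coin randomized protocols of constant cost. If it is hereditary, it also has adjacency labels of $O(\log n)$ bits~\cite{HWZ}.

These classes have an analytic description. The \emph{factorization norm} $\gamma_2(M)$ of a real matrix $M$ is the least $g$ for which one can write $M(u,v)=\langle p_u,q_v\rangle$ with Euclidean vectors of length at most $\sqrt g$. It equals the norm of $M$ as a Schur multiplier; see the survey~\cite{HH}. We write $\gamma_2(G)$ for the norm of the biadjacency matrix of $G$. Constant Equality cost implies bounded norm. The converse was conjectured by Hambardzumyan, Hatami, and Hatami~\cite{HHH} and proved in 2026 by Beke, Goh, Hatami, Jaffe, and Naylor~\cite{BGHJN}.

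Both descriptions assert that a graph has a good representation. Neither says what a graph without one must contain. This leads to two questions.
\begin{enumerate}
\item Which induced subgraphs have to be excluded for the factorization norm to be bounded?
\item Which classes defined by finitely many forbidden induced subgraphs have constant randomized communication cost?
\end{enumerate}

For the first question, three obstructions are known. The \emph{half-graph} $H_t$ has vertices $u_1,\dots,u_t$ and $v_1,\dots,v_t$, and edges $u_iv_j$ for $i\le j$. Its norm grows like $\log t$~\cite{KP}, and a class that excludes some induced half-graph is called \emph{stable}. Next, Balla, Hambardzumyan, and Tomon~\cite{BHT} proved that a $C_4$-free graph of degeneracy $d$ has norm $\Theta(\sqrt d)$. Finally, passing from $G$ to its bipartite complement $\wt G$ changes the norm by at most $1$, so the complements of these graphs are obstructions too.

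Matching upper bounds were known for particular families. Harms, Wild, and Zamaraev~\cite{HWZ} treated, among others, stable classes of interval graphs, permutation graphs, and $P_7$-free bipartite graphs. Harms and Zamaraev~\cite{HZ} showed that a hereditary class excluding a biclique has constant Equality cost exactly when it has bounded degeneracy. They also proved that stability suffices when both $G$ and $\wt G$ exclude a fixed subdivided star, or both exclude all long cycles, as induced subgraphs.

For the second question, a finitely defined class of constant cost must exclude a half-graph, a tree, and the bipartite complement of a tree. Harms and Zamaraev conjectured that this is sufficient~\cite[Section~1.2]{HZ}. Their theorem covers the case where both trees are subdivided stars.

\paragraph*{Our contribution.} We show that the list of three obstructions is complete.

\begin{theorem}\label{thm:main}
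For all positive integers $t,d$ there is a number $g$ such that every bipartite graph $G$ with $\gamma_2(G)>g$ contains one of the following as an induced subgraph:
\begin{itemize}[nosep]
\item the half-graph $H_t$;
\item a $C_4$-free graph of minimum degree larger than $d$;
\item the bipartite complement of a $C_4$-free graph of minimum degree larger than $d$.
\end{itemize}
\end{theorem}

One step of the proof is a compactness argument, and we give no explicit bound on $g$. Call a hereditary class of bipartite graphs \emph{degree-bounded} if its $C_4$-free members have bounded minimum degree. Then the first question has the following answer.

\begin{corollary}\label{cor:equiv}
For a hereditary class $\D$ of bipartite graphs, the following are equivalent:
\begin{enumerate}[(i),nosep]
\item $\D$ has constant Equality cost;
\item $\D$ has bounded factorization norm;
\item $\D$ is stable, and both $\D$ and $\{\wt G\colon G\in\D\}$ are degree-bounded.
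\end{enumerate}
\end{corollary}

The new implication is from (iii) to (ii). In the language of operator theory, an infinite Boolean matrix is a bounded Schur multiplier if and only if its finite submatrices satisfy (iii).

\paragraph*{Implications for communication.} Condition (iii) replaces the design of a protocol by a question about $C_4$-free graphs. For excluded trees that question is easy, and the conjecture of Harms and Zamaraev follows. This answers the second question.

\begin{corollary}\label{cor:trees}
For every $t$ and all trees $T_1,T_2$, the class of bipartite graphs with no induced $H_t$, $T_1$, or $\wt T_2$ has bounded factorization norm. Hence it has constant Equality cost, constant randomized communication cost, and adjacency labels of $O(\log n)$ bits.
\end{corollary}

K\"uhn and Osthus~\cite{KO} proved that $C_4$-free graphs of large minimum degree contain an induced subdivision of any fixed graph. So the same conclusions hold for every stable hereditary class in which both $G$ and $\wt G$ exclude all induced subdivisions of a fixed graph. This extends the result of~\cite{HZ} on long cycles.

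\paragraph*{Technical contribution.} The plan of the proof comes from the work of Dreier, Gajarsk\'y, and Pilipczuk~\cite{DGP} on reversing transductions. They cover the edges of a bipartite graph by \emph{branches}. In each branch one side lies in the neighborhood of a single vertex, the \emph{leader}, and every vertex belongs to boundedly many branches. They then complement each branch and recurse. The leaders met along the recursion form a half-graph, which bounds its depth. A related recursion, based on Gy\'arf\'as decompositions, appears in~\cite{HZ}.

The branches of~\cite{DGP} are found by eliminating near-twins, which exist because their classes have linear neighborhood complexity. Our graphs need not have near-twins. For example, let both sides be the set of cells of a large square grid, and join two cells if they share a row or a column. This graph has norm at most $3$, yet any two neighborhoods are far apart. Our main work is to construct branches from condition (iii) alone.

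\begin{lemma*}[simplified form of Lemmas~\ref{lem:main} and~\ref{lem:cost}]
If $\D$ satisfies (iii), then there is a number $\Delta$ with the following property. From every $G\in\D$ with $n$ vertices on each side, one can delete at most $n/16$ vertices and cover the remaining edges by rectangles $\alpha\times\beta$ so that
\begin{itemize}[nosep]
\item each of the sets $\alpha$ and $\beta$ has a common neighbor in $G$, and
\item every remaining vertex belongs to at most $\Delta$ rectangles.
\end{itemize}
\end{lemma*}

Two further ingredients adapt known ideas. The regularization in Section~\ref{sec:similar} is modeled on F\"uredi's homogeneous subfamilies~\cite{Furedi}, and the $C_4$-free graph extracted there is a finite analogue of the pseudoplanes of stability theory~\cite{Pillay}. The atoms in Section~\ref{sec:degree} are a version of the good sets of Malliaris and Shelah~\cite{MS}. The proof of Theorem~\ref{thm:main} does not use~\cite{BGHJN}.

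\paragraph*{Organization.} Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelims} fixes the definitions. Section~\ref{sec:main} proves the main lemma with $\Delta$ polynomial in an auxiliary parameter, the \emph{cost}. Section~\ref{sec:cost} shows that the cost is bounded. Section~\ref{sec:norm} derives Theorem~\ref{thm:main} and the corollaries.

\section{Technical overview}\label{sec:overview}

\paragraph*{From branches to the norm.} If every vertex lies in boundedly many branches, then inclusion--exclusion bounds the norm of the graph in terms of the norms of the branches. The deleted vertices do no harm, because in the dual formula for $\gamma_2$ they account for at most half of the norm. The recursion of~\cite{DGP} then finishes the proof.

\paragraph*{Using the hypothesis.} Our hypothesis concerns induced subgraphs only. A dense $C_4$-free pattern among the branches is not a contradiction in itself, since other edges may prevent it from being induced. We therefore work with \emph{splits}: partitions in which the leader of each part sees that part and no other. Stability and degree-boundedness imply that among many splits, two give a typical vertex nearly the same part, up to a constant factor.

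\paragraph*{Main lemma.} A graph has cost at most $Q$ if, for any weights on pairs of vertices, a $1/Q$ fraction of the weight can be captured by homogeneous blocks obtained by repeated splitting. We apply this to fractional matchings that are spread thinly with respect to the blocks found so far. Each application gives many vertices a part unlike their earlier ones, so the process stops soon. At that point, linear programming duality yields branches of overlap $Q^{O(1)}$. Moreover, the edges at each vertex use branches of only a constant number of different sizes, up to factors $Q^{O(1)}$.

\paragraph*{Bounding the cost.} We show that cost at most $Q$ implies cost $Q^{o(1)}$. Adding a vertex raises the cost by at most $2$, so the cost can never become large. The tool is a degree reduction lemma: unless we find suitable blocks, we can divide the maximum degree by a factor $\lambda^{-1}$ while keeping a $\lambda^{\theta}$ fraction of the weight, for arbitrarily small $\theta$. By the main lemma, each vertex needs this treatment only in a constant number of ranges of degrees, each of width $Q^{O(1)}$. The total loss is therefore $Q^{O(\theta)}$.

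\section{Preliminaries}\label{sec:prelims}

We write $[r]=\{1,\dots,r\}$ and $I+a=I\cup\{a\}$. For a family $\PP$ of disjoint sets, $\PP(v)$ is the member containing $v$. Two nonempty sets $P,P'$ are \emph{$\Lambda$-similar} if $|P\cap P'|\ge\max(|P|,|P'|)/\Lambda$.

\subsection{Graphs}

All graphs are finite and bipartite, with specified sides. For $G=(A,B,E)$ we regard $E$ as a subset of $A\times B$ and put $\wt G=(A,B,(A\times B)\setminus E)$. The subgraph induced by $\alpha\subseteq A$ and $\beta\subseteq B$ is $G[\alpha,\beta]$. A \emph{biclique} is a nonempty product set contained in $E$. A \emph{blow-up} of $G$ replaces each vertex by any number of twins, possibly zero. A \emph{branch} of $G$ is a pair $(\alpha,\beta)$ of nonempty sets with $\alpha\subseteq N(y)$ and $\beta\subseteq N(x)$ for some $y\in B$ and $x\in A$.

\subsection{The factorization norm}

We use the following standard facts; see~\cite{LSS}. Here $\|\cdot\|_\tr$ is the sum of the singular values.
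\begin{enumerate}[label=(N\arabic*),nosep]
\item\label{n1} Blow-ups do not increase $\gamma_2$, and $\gamma_2(\wt G)\le\gamma_2(G)+1$.
\item\label{n2} Let $M=\sum_iM_i$, where $\gamma_2(M_i)\le g$ and $M_i$ is supported on a rectangle. If each row and each column meets at most $r$ of these rectangles, then $\gamma_2(M)\le rg$. (Concatenate the factorizations.)
\item\label{n3} $\gamma_2(M)$ is the maximum of $\|(p_uM(u,v)q_v)_{u,v}\|_\tr$ over nonnegative unit vectors $p,q$.
\end{enumerate}
By~\ref{n3}, an $a\times b$ matrix satisfies $\|M\|_\tr\le\sqrt{ab}\,\gamma_2(M)$. Approximating the numbers $p_u^2,q_v^2$ by rationals with a common denominator $n$ also gives
\begin{equation}\label{eq:dual}
\gamma_2(G)=\sup\|M\|_\tr/n,
\end{equation}
where the supremum is over all $n$ and all $n\times n$ biadjacency matrices $M$ of blow-ups of $G$.

\subsection{Graph classes}

Fix positive integers $t,d$. Let $\C$ be the class of graphs $G$ such that neither $G$ nor $\wt G$ contains, as an induced subgraph, $H_t$ or a $C_4$-free graph of minimum degree larger than $d$. This class is closed under bipartite complements and under exchanging the sides. It is closed under blow-ups because the excluded graphs have no twins. Unless stated otherwise, constants depend only on $t$ and $d$.

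The \emph{rank} of $P\subseteq B$, or its Littlestone dimension, is defined as follows. The empty set has rank $-1$, and nonempty sets have rank at least $0$. For $r\ge0$, we have $\rk(P)\ge r+1$ if for some $x\in A$ both $P\cap N(x)$ and $P\setminus N(x)$ have rank at least $r$. Rank is monotone under inclusion. If $P\ne\emptyset$, then for every $x$ one of these two sets has smaller rank than $P$.

\begin{lemma}[Shelah; see {\cite[Lemma~6.7.9]{Hodges}}]\label{lem:rank}
There is $h=h(t)$ such that $\rk(B)\le h$ in every graph $(A,B,E)$ with no induced $H_t$.
\end{lemma}

\subsection{Splits and block systems}

\begin{definition}
Let $V$ be a subset of one side of $G$. A partition $\PP$ of $V$ is a \emph{positive split} if each $P\in\PP$ equals $N_G(\ell)\cap V$ for some vertex $\ell$, called its \emph{leader}. It is a \emph{negative split} if it is a positive split in $\wt G$, and a \emph{trivial split} if it has at most one part.

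Put $k=2t$. The partition $\PP$ is an \emph{iterated split} if there are partitions $\{V\}=\PP^0,\PP^1,\dots,\PP^k=\PP$ such that $\PP^l$ arises from $\PP^{l-1}$ by replacing each part with a split of it, of any of the three kinds.
\end{definition}

Every split is an iterated split. Restricting an iterated split to a subset of $V$, and dropping empty parts, gives an iterated split of that subset.

\begin{definition}
A \emph{block system} in $G$ is a family of pairs $(\alpha_i,\beta_i)$ of nonempty sets $\alpha_i\subseteq A$, $\beta_i\subseteq B$ such that
\begin{itemize}[nosep]
\item each $G[\alpha_i,\beta_i]$ is complete or edgeless, and
\item the sets $\alpha_i$ are disjoint and form an iterated split of their union, and so do the sets $\beta_i$.
\end{itemize}
The \emph{cost} of $G$ is the least positive integer $Q$ with the following property. For every induced subgraph $H=G[A',B']$ and every nonnegative rational weighting $\pi$ of $A'\times B'$, some block system in $H$ satisfies $\sum_i\pi(\alpha_i\times\beta_i)\ge\pi(A'\times B')/Q$.
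\end{definition}

\begin{lemma}\label{lem:basic}
We have $\cost(\wt G)=\cost(G)$, and blow-ups do not increase the cost. For every $u\in A$ we have $\cost(G)\le\cost(G-u)+2$.
\end{lemma}
\begin{proof}
The graphs $G$ and $\wt G$ have the same block systems. For a blow-up, add up the weights over twins, take a block system in the underlying induced subgraph of $G$, and pull it back. For the last statement, let $Q=\cost(G-u)$. Divide the total weight into the weight $w_0$ of pairs avoiding $u$, the weight $w_1$ of edges at $u$, and the weight $w_2$ of non-edges at $u$. Some block system has weight at least $w_0/Q$, and each of $w_1,w_2$ is attained by a system with at most one block. The largest of these three numbers is at least $(w_0+w_1+w_2)/(Q+2)$.
\end{proof}

\section{Main lemma}\label{sec:main}

This section proves the following statement. Item~\ref{m1} is what we need to bound the norm. The other items serve to bound the cost.

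\begin{lemma}\label{lem:main}
There are positive integers $C,R$ with the following property. Let $G=(A,B,E)\in\C$ have $|A|=|B|=n\ge1$ and cost at most $Q$, where $Q\ge2$ is an integer, and put $\Delta=Q^C$. Then there are an induced subgraph $G'$ missing at most $n/16$ vertices, a set $\Gamma$ of branches of $G$, and for each edge $e$ of $G'$ a branch $(\alpha_e,\beta_e)\in\Gamma$ with $e\in\alpha_e\times\beta_e$, such that:
\begin{enumerate}[label=\textup{(M\arabic*)},itemsep=1pt]
\item\label{m1} Every vertex of $G'$ lies in at most $\Delta$ branches of $\Gamma$.
\item\label{m2} For $(\alpha,\beta)\in\Gamma$, the sizes $|\alpha|$ and $|\beta|$ differ by a factor of at most $\Delta$.
\item\label{m3} Over the edges $e$ of $G'$ at a fixed vertex of $A$, the set $\alpha_e$ takes at most $R$ values. The same holds for $\beta_e$ at a fixed vertex of $B$.
\item\label{m4} There are weights $z(\tau,\alpha,\beta)\ge0$, indexed by bicliques $\tau$ of $G$ and branches $(\alpha,\beta)\in\Gamma$, with
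\[
\sum_{\tau,\alpha,\beta}z(\tau,\alpha,\beta)\,|\alpha|\le\Delta n
\qquad\text{and}\qquad
\sum_{\tau\ni e}z(\tau,\alpha_e,\beta_e)\ge1\quad\text{for all }e\in E(G').
\]
\end{enumerate}
\end{lemma}

The constant $R$ comes from the next lemma, whose proof is deferred to Section~\ref{sec:similar}.

\begin{lemma}\label{lem:dissimilar}
There are positive integers $R,K$ with the following property. Let $\PP_1,\dots,\PP_R$ be families of disjoint subsets of an $n$-vertex side of a graph in $\C$. Suppose that each of them restricts to an iterated split of a set $W$, and that for every $v\in W$ no two of the sets $\PP_1(v),\dots,\PP_R(v)$ are $\Lambda$-similar. Then $|W|\le RKn/\Lambda$.
\end{lemma}

\subsection{The procedure}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Put
\[
\eps=\tfrac1{100},\qquad m=8RQ/\eps,\qquad \Lambda=2RKm^R/\eps,\qquad L=8m^2\Lambda^3Q/\eps .
\]
These numbers are polynomial in $Q$. Hence we can fix $C$ so that $Q^C\ge4R^2L^2$ for all $Q\ge2$.

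Each vertex keeps a \emph{list}, initially empty, of at most $R$ subsets of its side that contain it. A vertex with $R$ entries is \emph{full}. A \emph{tile} is a triple $(X\times Y,\alpha,\beta)$ such that $X\times Y$ is a biclique, $\alpha$ is on the list of every vertex of $X$, $\beta$ is on the list of every vertex of $Y$, and $|\alpha|,|\beta|$ differ by a factor of at most $L$.

Consider the following linear program. It has a variable $\pi(e)\ge0$ for each edge $e$ with no full endpoint, and $\pi$ is zero on all other pairs.
\begin{equation}\label{eq:lp}
\text{Maximize }\pi(E)\text{ subject to }
\begin{cases}
\sum_{e\ni v}\pi(e)\le1&\text{for every vertex }v,\\
\pi(\tau)\le|\alpha|/L&\text{for every tile }(\tau,\alpha,\beta).
\end{cases}
\end{equation}
As long as the optimum is at least $\eps n$, we perform the following \emph{round}.
\begin{enumerate}[nosep]
\item Take a rational optimal solution $\pi$ and a block system of weight at least $\eps n/Q$.
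\item Discard the blocks $(\alpha,\beta)$ with $\pi(\alpha\times\beta)<\frac{\eps}{4Q}(|\alpha|+|\beta|)$.
\item Each non-full vertex of a remaining block appends its side of that block to its list, unless the list already has a $\Lambda$-similar entry.
\end{enumerate}
The remaining blocks have total weight at least $\eps n/(2Q)$. Each has positive weight and so is complete. In particular, every set on a list has a common neighbor. Since $\pi(\alpha\times\beta)\le\min(|\alpha|,|\beta|)$, the sides of a remaining block differ in size by a factor of at most $4Q/\eps$.

\smallskip\noindent\emph{There are at most $m$ rounds.}
Consider a round preceded by at most $m$ others, and a remaining block $(\alpha,\beta)$. Call an edge $uv\in\alpha\times\beta$ of positive weight \emph{old} if neither endpoint extends its list. Then $u$ lists a set $\alpha_0$ that is $\Lambda$-similar to $\alpha$, and $v$ lists a set $\beta_0$ that is $\Lambda$-similar to $\beta$. The sets from one round are disjoint, so there are at most $m\Lambda$ candidates for $\alpha_0$ and at most $m\Lambda$ for $\beta_0$.

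Fix a pair $(\alpha_0,\beta_0)$ that occurs. Let $X$ consist of the vertices of $\alpha$ that list $\alpha_0$, and $Y$ of the vertices of $\beta$ that list $\beta_0$, at the start of the round. The sizes of $\alpha_0$ and $\beta_0$ differ by a factor of at most $4Q\Lambda^2/\eps\le L$. So $(X\times Y,\alpha_0,\beta_0)$ is a tile, and $\pi(X\times Y)\le|\alpha_0|/L\le\Lambda|\alpha|/L$. The old edges of the block therefore weigh at most
\[
m^2\Lambda^3|\alpha|/L=\eps|\alpha|/(8Q)\le\pi(\alpha\times\beta)/2 .
\]
Thus edges of total weight at least $\eps n/(4Q)$ have an endpoint that extends its list. By the vertex constraints in~\eqref{eq:lp}, at least $\eps n/(4Q)$ lists grow. After $m+1$ rounds the lists would have more than $2Rn$ entries in total, which is impossible.

\smallskip\noindent\emph{Few vertices are full.}
The entries of a full vertex come from $R$ different rounds and are pairwise not $\Lambda$-similar. Apply Lemma~\ref{lem:dissimilar} to each side and each set of $R$ rounds. This shows that at most $2m^R\cdot RKn/\Lambda=\eps n$ vertices are full at the end.

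\smallskip\noindent\emph{The branches.}
When the procedure stops, the dual of~\eqref{eq:lp} gives weights $z_v\ge0$ on vertices and $z_T\ge0$ on tiles with
\[
\sum_vz_v+\sum_{T=(\tau,\alpha,\beta)}z_T|\alpha|/L<\eps n .
\]
For every edge $uv$ with no full endpoint, $z_u+z_v$ plus the weight of the tiles whose biclique contains $uv$ is at least $1$. Delete the full vertices and the at most $4\eps n$ vertices with $z_v\ge1/4$. Every remaining edge $e=uv$ lies in tiles of total weight at least $1/2$. These tiles take $\alpha$ from the list of $u$ and $\beta$ from the list of $v$, so one pair $(\alpha_e,\beta_e)$ accounts for weight at least $1/(2R^2)$. This pair is a branch. Let $\Gamma$ be the set of the chosen pairs. Then~\ref{m2} and~\ref{m3} hold.

For $(\alpha,\beta)\in\Gamma$, put $z(\tau,\alpha,\beta)=2R^2z_T$ if $T=(\tau,\alpha,\beta)$ is a tile, and $z(\tau,\alpha,\beta)=0$ otherwise. Then $\sum z(\tau,\alpha,\beta)|\alpha|\le2R^2L\eps n$, and~\ref{m4} holds. Each member of $\Gamma$ carries total weight at least $1$, so
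\[
\sum_{(\alpha,\beta)\in\Gamma}(|\alpha|+|\beta|)\le(1+L)\cdot2R^2L\eps n\le\Delta\eps n .
\]
Deleting at most $\eps n$ further vertices gives~\ref{m1}. In total we have deleted at most $6\eps n\le n/16$ vertices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:dissimilar}}\label{sec:similar}

It is enough to find a single vertex with two similar parts.

\begin{lemma}\label{lem:similar}
There are positive integers $R,K$ with the following property. If $\PP_1,\dots,\PP_R$ are iterated splits of a nonempty set $V$ in a graph $G\in\C$, then $\PP_i(v)$ and $\PP_j(v)$ are $K$-similar for some $v\in V$ and $i\ne j$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:dissimilar}]
Whenever a set $P$ in some $\PP_i$ contains at least one but fewer than $K|P|/\Lambda$ of the remaining elements of $W$, remove these elements. This removes at most $RKn/\Lambda$ elements in total. Suppose that a nonempty set $V$ is left. Lemma~\ref{lem:similar}, applied to the restrictions to $V$, gives $P=\PP_i(v)$ and $P'=\PP_j(v)$ with
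\[
|P\cap P'|\ge\max(|P\cap V|,|P'\cap V|)/K\ge\max(|P|,|P'|)/\Lambda .
\]
This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:similar}]
We take $R=R_1^k+1$, where $R_1=R_1(t,d)$ is given by Claim~\ref{cl:closures} below and does not depend on $R$. For each $i$, fix the partitions $\PP_i^0,\dots,\PP_i^k$, the kinds of the splits, and the leaders. Let $\Omega=[R]\times[k]$ be the set of \emph{coordinates}, and write $\PP_a=\PP_i^l$ for $a=(i,l)$. For $I\subseteq\Omega$, the \emph{$I$-cell} of $v$ is $Z_I(v)=V\cap\bigcap_{a\in I}\PP_a(v)$.

\smallskip\noindent\emph{Regularization.}
Put $\omega=|\Omega|$, $r=\omega2^\omega$, $T=(r+1)2^r3^\omega$, and $c=1/(2^{\omega+1}T)$. Define $K_0=1$ and $K_{j+1}=(\omega+1)^3K_j^{\omega+1}/c$, and let $K=K_r$.

Each $v$ has $r$ ratios $|Z_I(v)|/|Z_{I+a}(v)|$, one for each pair $(I,a)$. So for some $j\in\{0,\dots,r\}$ none of them lies in $(K_j,K_{j+1}]$. The \emph{type} of $v$ records such a $j$, the set of pairs whose ratio is at most $K_j$, and, for each $(i,l)$, the kind of the split applied to $\PP_i^{l-1}(v)$. There are at most $T$ types.

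Take at least $|V|/T$ vertices of one type. Whenever a cell $Z$ contains at least one but fewer than $c|Z|$ of them, remove those. This removes at most $2^\omega c|V|=|V|/(2T)$ vertices, so a nonempty set $W$ remains.

Let $\kappa=K_j$ for the common value of $j$, and put $\kappa^+=cK_{j+1}=(\omega+1)^3\kappa^{\omega+1}$. Let $\cl(I)$ be the set of coordinates $a$ for which the ratio of $(I,a)$ is at most $\kappa$ on $W$. For every $I$-cell $Z$ that meets $W$ we have:
\begin{enumerate}[label=(C\arabic*),nosep]
\item\label{c1} if $a\in\cl(I)$, then $Z\cap W$ meets at most $\kappa$ parts of $\PP_a$;
\item\label{c2} if $a\notin\cl(I)$, then each part of $\PP_a$ contains less than a $1/\kappa^+$ fraction of $Z\cap W$.
\end{enumerate}
Clearly $I\subseteq\cl(I)$. Suppose that $I'\subseteq\cl(I)$ and $a\in\cl(I')$. By~\ref{c1}, the set $Z\cap W$ meets at most $\kappa^\omega$ $I'$-cells, and hence at most $\kappa^{\omega+1}$ parts of $\PP_a$. So $a\in\cl(I)$ by~\ref{c2}. Therefore $\cl$ is a closure operator on $\Omega$.

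\begin{claim}\label{cl:closures}
There is $R_1=R_1(t,d)$ with the following property. Let $F\subseteq\Omega$ be closed, and let $J$ be a set of coordinates $(i,l)$ with $l=1$ or $(i,l-1)\in F$. Then there are at most $R_1$ distinct sets $\cl(F+a)$ with $a\in J$.
\end{claim}

\begin{proof}
Each coordinate has a single kind of split on $W$. Coordinates in $J$ of the trivial kind belong to $F$. The other two kinds are exchanged by complementing $G$, so it suffices to give a bound when all of $J$ is positive. In that case, if an $F$-cell $Z$ meets $W$, $a\in J$, and $P\in\PP_a$ meets $Z$, then the leader $\ell$ of $P$ satisfies
\begin{equation}\label{eq:leader}
N(\ell)\cap Z=P\cap Z .
\end{equation}
Call the sets $\cl(F\cup S)$ with $S\subseteq J$ \emph{flats}.

We first show that there is no chain of flats $F_0\subsetneq F_1\subsetneq\dots\subsetneq F_t$. Otherwise pick $a_p\in J\cap(F_p\setminus F_{p-1})$ for $p\in[t]$, and fix $v\in W$. Since $\kappa^+>\omega$, property~\ref{c2} gives a vertex $v_q\in Z_{F_q}(v)$ that lies outside $\PP_a(v)$ for all $a\notin F_q$. By~\eqref{eq:leader}, the leader of $\PP_{a_p}(v)$ is adjacent to $v_q$ exactly when $p\le q$. This is an induced $H_t$, a contradiction.

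For a flat $I$, let $\nu(I)$ be the number of distinct sets $\cl(I+a)$ with $a\in J\setminus I$. The largest flat has $\nu=0$, and chains of flats have bounded length. So it remains to prove the following: if $\nu(I')\le\mu$ for all flats $I'\supsetneq I$, then $\nu(I)$ is bounded in terms of $\mu$ and $d$.

Suppose that $\nu(I)$ is large, and choose $a_1,a_2,\ldots\in J\setminus I$ with distinct closures $I_p=\cl(I+a_p)$. For fixed $p$, the set $I_{pq}=\cl(I+a_p+a_q)=\cl(I_p+a_q)$ takes at most $\mu+1$ values; enumerate them. Color a pair $p<q$ by the positions of $I_{pq}$ in the enumerations for $p$ and for $q$. Put $D=2d+2$. Ramsey's theorem gives a monochromatic set of $D+1$ indices. On this set, for $p<q$, the flat $I_{pq}$ depends only on $p$ and also only on $q$. It is therefore a single flat $I^*$. At most one index has $I_p=I^*$. We thus obtain a set $S\subseteq J$ of size $D$ such that
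\[
a'\notin\cl(I+a)\quad\text{and}\quad S\subseteq\cl(I+a+a')\qquad\text{for all distinct }a,a'\in S .
\]

Fix an $I$-cell $Z$ that meets $W$. Form a hypergraph whose nodes are the pairs $(a,P)$ with $a\in S$ and $P\in\PP_a$ meeting $Z\cap W$. Its hyperedges are the distinct sets $\{(a,\PP_a(v))\colon a\in S\}$ for $v\in Z\cap W$. Let $u$ be the number of nodes. By~\ref{c2} for $I+a$, every node lies in at least $\kappa^+$ hyperedges. By~\ref{c1} for $I+a+a'$, two nodes lie in at most $\kappa^D$ common hyperedges. Since $D\le\omega$, a greedy choice gives at least $\kappa^+u/(D^3\kappa^D)\ge u$ hyperedges, any two of which share at most one node.

Take $u$ of these hyperedges, and a vertex of $Z\cap W$ realizing each. Take also the leaders of the $u$ nodes. The leaders are distinct by~\eqref{eq:leader}, since $P\cap Z=P'\cap Z$ for nodes $(a,P),(a',P')$ with $a\ne a'$ would contradict~\ref{c2}. By~\eqref{eq:leader}, these $2u$ vertices induce a $C_4$-free graph with $Du$ edges. It has an induced subgraph of minimum degree at least $D/2>d$, which contradicts $G\in\C$.
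\end{proof}

We have $\cl(\{(i,l)\})=\cl(F+(i,l))$, where $F=\cl(\{(i,l-1)\})$ if $l>1$ and $F=\cl(\emptyset)$ if $l=1$. By the claim and induction on $l$, the sets $\cl(\{(i,l)\})$ with $i\in[R]$ take at most $R_1^l$ values. Since $R>R_1^k$, there are $i\ne j$ with $\cl(\{(i,k)\})=\cl(\{(j,k)\})$. By the definition of $\cl$, the sets $\PP_i(v)$ and $\PP_j(v)$ are $\kappa$-similar for every $v\in W$, and $\kappa\le K$.
\end{proof}

\section{Bounding the cost}\label{sec:cost}

We now remove the dependence on $Q$ from Lemma~\ref{lem:main}.

\begin{lemma}\label{lem:cost}
There is an integer $Q_0\ge2$ such that every graph in $\C$ has cost at most $Q_0$.
\end{lemma}

Section~\ref{sec:samples} reduces this to a statement about one level of splitting, Lemma~\ref{lem:level}. Section~\ref{sec:degree} proves the degree reduction lemma, and Section~\ref{sec:level} combines it with the main lemma.

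\subsection{Samples}\label{sec:samples}

A \emph{sample} of $G=(A,B,E)$ is a finite set $V$ in which each element $v$ is assigned a pair $(a(v),b(v))\in A\times B$. Repetitions are allowed, so samples represent integer weightings. We regard $V$ as a digraph, possibly with loops, with an arc $u\to v$ whenever $a(u)b(v)\in E$. Out- and in-neighborhoods are written $N^+$ and $N^-$. A subset has \emph{degree at most $s$} if all out- and in-degrees in the digraph it induces are at most $s$.

Let $G_V$ be the bipartite graph on two copies of $V$ whose edges are the arcs. It is a blow-up of $G$. When we speak of the rank of a subset of $V$, or of a split of it, we mean its copy on the second side of $G_V$.

\begin{lemma}\label{lem:level}
For every $\theta\in(0,1)$ the following holds for all sufficiently large integers $Q$. If $G\in\C$ has cost at most $Q$, then every sample $V$ of $G$ has a subset $W$ with $|W|\ge Q^{-\theta}|V|$ such that either
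\begin{itemize}[nosep]
\item $W$ induces no arcs, or
\item $W$ has a partition in which each part $P$ satisfies $P=N^+(x_P)\cap W=N^-(y_P)\cap W$ for some $x_P,y_P\in V$.
\end{itemize}
\end{lemma}

The next proof is our first use of the recursion of~\cite{DGP}.

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Choose $Q_0\ge2$ so that Lemma~\ref{lem:level} holds with $\theta=1/(2k)$ for all $Q\ge Q_0$. We use induction on $|A|$. If $A=\emptyset$, the cost is $1$. Otherwise Lemma~\ref{lem:basic} gives $\cost(G)\le Q\coloneqq Q_0+2$. Let $H$ be an induced subgraph of $G$ with a weighting $\pi$. After scaling, $\pi$ is represented by a sample $V$ of $H$, which we may assume to be nonempty. Both $H$ and $\wt H$ have cost at most $Q$.

Start with $V$ as a single unfinished part. In round $i=1,\dots,k$, apply Lemma~\ref{lem:level} to every unfinished part, viewed as a sample of $H$ if $i$ is odd and of $\wt H$ if $i$ is even. In the first outcome, replace the part by the subset found and declare it finished. In the second outcome, replace it by the new parts, which are unfinished. At least $Q^{-1/2}|V|$ elements survive all the rounds.

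Suppose that a part is still unfinished at the end. Let $V=P_0\supseteq P_1\supseteq\dots\supseteq P_{2t}$ be the chain of parts leading to it. There are $x_i,y_i\in P_{i-1}$ such that, for all $v\in P_i$, the pairs $a(x_i)b(v)$ and $a(v)b(y_i)$ are edges of $H$ for odd $i$ and non-edges for even $i$. If $i\le j$ then $y_{2j}\in P_{2i-1}$, and if $i>j$ then $x_{2i-1}\in P_{2j}$. So $a(x_{2i-1})b(y_{2j})$ is an edge exactly when $i\le j$. This is an induced $H_t$, a contradiction.

Hence every final part $P$ is finished, and $H[a(P),b(P)]$ is complete or edgeless. Whenever a part is divided, the vertices $b(y_P)$ show that the images under $a$ of the new parts are disjoint and form a positive or negative split of their union. The vertices $a(x_P)$ show the same for the images under $b$. After restricting to the surviving elements, we see that the pairs $(a(P),b(P))$ form a block system in $H$. Its weight is at least $|V|/\sqrt{Q_0+2}\ge|V|/Q_0$. Thus $\cost(G)\le Q_0$.
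\end{proof}

\subsection{Degree reduction}\label{sec:degree}

The results of this subsection make no assumption on the cost. A \emph{cluster} in a sample $V$ is a nonempty subset of $N^+(x)\cap N^-(y)$ for some $x,y\in V$.

\begin{lemma}\label{lem:reduce}
For every $\theta\in(0,1)$ there is $\delta\in(0,1)$ with the following property. Let $V$ be a sample of a graph in $\C$, of degree at most $s$, where $s>0$. Then
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item\label{ra} for some $\lambda\in[\delta,1/2]$, there is a subset of size at least $\lambda^\theta|V|$ and degree at most $\lambda s$; or
\item\label{rb} there are disjoint clusters, each of size at least $\delta s$, that cover at least $\delta|V|$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples $(V_n,s_n)$ for values $\delta_n\to0$. We drop the index $n$ and pass to subsequences finitely many times. In this proof a \emph{constant} is any number independent of $n$, and $o(1)$ terms are uniform over all elements and sets involved.

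A \emph{layer} is a family of disjoint subsets of $V$, called \emph{atoms}, such that for some constant $\kappa>0$:
\begin{itemize}[nosep]
\item every atom $P$ has $|P|\ge\kappa s$ and is contained in $N^+(x_P)$ for some $x_P\in V$;
\item for every atom $P$ and every $x\in V$, one of $P\cap N^+(x)$ and $P\setminus N^+(x)$ has size $o(|P|)$.
\end{itemize}
Let $\eta=1/(h+1)$, with $h$ from Lemma~\ref{lem:rank}. We will construct any fixed number of layers, each covering at least $\eta|V|/16$ elements, such that
\begin{equation}\label{eq:transverse}
|P\cap P'|=o(|P|)\qquad\text{whenever the atom $P$ is in an earlier layer than the atom $P'$.}
\end{equation}
This will contradict Lemma~\ref{lem:dissimilar}.

Suppose that $i\ge0$ layers have been built, with a common constant $\kappa$. Say that $x$ \emph{owns} an atom if at least half of it lies in $N^+(x)$. Every element owns at most $2i/\kappa$ atoms. Let $D(x)$ be the set of out-neighbors of $x$ that lie in no atom owned by $x$. Put $p=2^{-i-2i/\kappa}$, and fix a constant $\lambda\in(0,1/2]$ with $\lambda^\theta\le p/4$. Let $\Ss$ be a maximal family of disjoint sets of size at least $\lambda s/2$, each contained in some $D(x)$.

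\smallskip\noindent\emph{Step 1: for large $n$, fewer than $|V|/4$ elements lie in an atom that they own.}
Otherwise $i\ge1$, and one layer accounts for at least $|V|/(4i)$ such elements. For an atom $P$ of that layer, let $P^\circ$ be the set of elements of $P$ that own $P$. The sets $P^\circ$ with $|P^\circ|\ge|P|/(8i)$ have total size at least $|V|/(8i)$. For each of them, averaging gives some $y\in P$ that is an out-neighbor of at least half of $P^\circ$. The sets $P^\circ\cap N^-(y)$ are disjoint clusters of size at least $\kappa s/(16i)$, and they cover at least $|V|/(16i)$ elements. So~\ref{rb} holds once $\delta_n$ is small, a contradiction.

\smallskip\noindent\emph{Step 2: for large $n$, the family $\Ss$ covers at least $|V|/4$ elements.}
Otherwise at least $|V|/2$ elements lie neither in $\bigcup\Ss$ nor in an atom that they own. Mark each atom independently with probability $1/2$. Keep such an element if all the atoms containing it are marked and all the atoms it owns are unmarked. This has probability at least $p$, so some marking keeps at least $p|V|/2$ elements.

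If $u\to v$ is an arc between kept elements, then $v\in D(u)\setminus\bigcup\Ss$. By the maximality of $\Ss$, this set has fewer than $\lambda s/2$ elements. So the kept set has out-degrees below $\lambda s/2$, and at least half of its elements have in-degree at most $\lambda s$ in it. These elements witness~\ref{ra} once $\delta_n\le\lambda$, a contradiction.

\smallskip\noindent\emph{Step 3: refining $\Ss$ to a layer.}
Call a set \emph{$\xi$-large} if it is a subset of some $S\in\Ss$ and has size at least $\xi|S|$. Let $f_n(r,\xi)$ be the largest fraction of $\bigcup\Ss$ that can be covered by disjoint $\xi$-large sets of rank at most $r$. Put
\[
f(r)=\sup_{\xi>0}\ \limsup_{n\to\infty}f_n(r,\xi).
\]
Then $f(-1)=0$ and $f(h)=1$, so $f(r)-f(r-1)\ge\eta$ for some $r\ge0$. Fix $\xi>0$ and a subsequence along which $f_n(r,\xi)\ge f(r)-\eta/4$, and let $\PP$ be a family witnessing this. For each fixed $\zeta>0$ we have $f_n(r-1,\zeta)\le f(r-1)+\eta/4$ for large $n$. Hence the same holds with $\zeta=\zeta_n$ for a sequence $\zeta_n$ tending to $0$ slowly enough.

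From each $P\in\PP$, repeatedly remove $\zeta_n$-large subsets of rank less than $r$ until there are none, and call the remainder $P'$. The remainders cover at least an $\eta/2$ fraction of $\bigcup\Ss$. Those with $|P'|\ge\eta|P|/4$ cover at least an $\eta/4$ fraction, that is, at least $\eta|V|/16$ elements. We take them as the new atoms.

A new atom $P'\subseteq S\in\Ss$ has size at least $\eta\xi|S|/4\ge\eta\xi\lambda s/8$. For every $x$, one of $P'\cap N^+(x)$ and $P'\setminus N^+(x)$ has rank less than $r$, and hence size less than $\zeta_n|S|=o(|P'|)$. So the new atoms form a layer. To check~\eqref{eq:transverse}, take $x$ with $P'\subseteq D(x)$, and let $P$ be an earlier atom. If $x$ owns $P$, then $P\cap P'=\emptyset$. Otherwise $|P\cap P'|\le|P\cap N^+(x)|=o(|P|)$.

\smallskip\noindent\emph{Step 4: the contradiction.}
Build $32R/\eta$ layers. On average an element is covered by at least $2R$ of them. So for a constant $c>0$ there are $R$ layers that all cover a common set of at least $c|V|$ elements. Discard the other layers. At most $R|V|/(\kappa s)$ atoms remain, so $\sum_P|N^+(x_P)|\le R|V|/\kappa$. Hence at least half of the elements $v$ of the common set satisfy $x_P\to v$ for at most $2R/(\kappa c)$ atoms $P$.

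Mark each atom independently with probability $1/2$. Keep such an element $v$ if, among the atoms $P$ with $x_P\to v$, exactly those containing $v$ are marked. Some marking keeps a set $W$ of size at least $c'|V|$, for a constant $c'>0$. An atom $P$ that meets $W$ is marked, so $N^+(x_P)\cap W=P\cap W$. Thus each of the $R$ layers restricts to a positive split of $W$. By~\eqref{eq:transverse}, for large $n$ no two atoms from different layers are $(2RK/c')$-similar. Lemma~\ref{lem:dissimilar} gives $|W|\le c'|V|/2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:reduce}
Let $\theta,\delta,V,s$ be as in Lemma~\ref{lem:reduce}, and let $0<s_0\le s$. Then there is $W\subseteq V$ with $|W|\ge\delta(s_0/s)^\theta|V|$ that is of one of the following two forms.
\begin{itemize}[nosep]
\item \emph{Sparse:} $W$ has degree at most $s_0$.
\item \emph{Clustered:} $W$ is partitioned into sets $P\subseteq N^+(x_P)\cap N^-(y_P)$, with $x_P,y_P\in V$, such that $|P|\ge\delta s_0$ and both $|N^+(x_P)\cap W|$ and $|N^-(y_P)\cap W|$ are at most $|P|/\delta$.
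\end{itemize}
\end{corollary}
\begin{proof}
Maintain a subset $V'$ of degree at most $s'$ with $|V'|\ge(s'/s)^\theta|V|$, starting from $V'=V$ and $s'=s$. While $s'>s_0$, apply Lemma~\ref{lem:reduce} to $V'$. In case~\ref{rb}, the union of the clusters is a clustered set of the required size. In case~\ref{ra}, pass to the subset and replace $s'$ by $\lambda s'$. If only case~\ref{ra} occurs, we end with $\delta s_0\le s'\le s_0$, and $V'$ is a sparse set of the required size.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:level}}\label{sec:level}

\begin{proof}
Let $n=|V|\ge1$. Apply Lemma~\ref{lem:main} to $G_V$, and discard the at most $n/16$ elements that lose one of their two copies. The \emph{scale} of a remaining arc $e$ is $|\alpha_e|$. By~\ref{m1} and~\ref{m2}, for every $s>0$,
\begin{equation}\label{eq:degree}
\text{each element has at most $\Delta^2s$ out-arcs, and at most $\Delta^2s$ in-arcs, of scale at most $s$.}
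\end{equation}
The \emph{anchors} of an element are the numbers $|\alpha_e|$ for its out-arcs and $|\beta_e|$ for its in-arcs. By~\ref{m3} an element has at most $2R$ anchors. By~\ref{m2}, the scale of each arc at it is within a factor $\Delta$ of one of them.

\smallskip\noindent\emph{Windows.}
Put $w=24R$ and choose $\sigma\in[0,w)$ uniformly at random. Divide the positive reals into \emph{windows} $[s,\Delta^ws)$, where $s=\Delta^{\sigma+wi}$ and $i\in\mathbb Z$. An anchor is within a factor $\Delta^3$ of an endpoint of a window with probability $6/w$. So we can fix $\sigma$ such that at least $n/4$ elements have no anchor of this kind. Discard all the other elements.

Assign to each element exactly $2R$ windows, including all the windows that contain its anchors. Color the windows independently and uniformly with colors from $[2R]$. Keep an element if its $j$-th highest window has color $j$ for every $j$. Some coloring keeps a set $V_0$ with $|V_0|\ge(2R)^{-2R}n/4$.

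The scale of an arc in $V_0$ lies in a window $[s,\Delta^ws)$ assigned to both of its ends, and in fact it lies in $[\Delta^2s,\Delta^{w-2}s]$. We give the arc the color of this window. Thus the window of an arc of color $j$ is the $j$-th window of both ends.

\smallskip\noindent\emph{Parameters.}
Put $\theta'=\theta/(4CRw)$, let $\delta$ be given by Lemma~\ref{lem:reduce} for $\theta'$, and put $\rho=\frac\delta4\Delta^{-w\theta'}$. Then $\rho^{2R}=(\delta/4)^{2R}Q^{-\theta/2}$, and $\delta$ does not depend on $Q$. So for large $Q$,
\begin{equation}\label{eq:large}
\tfrac\delta8\,\rho^{2R}|V_0|\ge Q^{-\theta}n\ge n/\Delta .
\end{equation}

\smallskip\noindent\emph{Removing one color at a time.}
We construct sets $V_0\supseteq V_1\supseteq\dots\supseteq V_{2R}$ such that $|V_j|\ge\rho^j|V_0|$ and $V_j$ induces no arc of color at most $j$, unless we reach the second outcome of the lemma on the way. The set $V_{2R}$ has no arcs, so by~\eqref{eq:large} it gives the first outcome.

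Given $V_{j-1}$, let $U_s$ be the set of its elements whose $j$-th window starts at $s$. Every arc of $V_{j-1}$ at an element of $U_s$ has scale at most $\Delta^{w-2}s$. If its other end is outside $U_s$, then its color is larger than $j$, so its scale is at most $s/\Delta^2$. By~\eqref{eq:degree}:
\begin{itemize}[nosep]
\item $U_s$ has degree at most $\Delta^ws$;
\item each element of $U_s$ has at most $s$ out-neighbors and at most $s$ in-neighbors in $V_{j-1}\setminus U_s$.
\end{itemize}
Apply Corollary~\ref{cor:reduce} to $U_s$, with exponent $\theta'$, degree bound $\Delta^ws$, and $s_0=s$. We get $W_s\subseteq U_s$ with $|W_s|\ge4\rho|U_s|$. Let $W'$ be the union of the sparse sets $W_s$ or the union of the clustered ones, whichever is larger. Then $|W'|\ge2\rho|V_{j-1}|$. We distinguish two cases.

\begin{enumerate}
\item \emph{The sets are clustered.} Then $W'$ is partitioned into clusters. For a cluster $P\subseteq W_s$, each of $N^+(x_P)$ and $N^-(y_P)$ contains at most $|P|/\delta+s\le2|P|/\delta$ elements of $W'$. Select each cluster independently with probability $p=\delta/8$. Let $W$ consist of the elements of selected clusters that lie in $N^+(x_{P'})\cup N^-(y_{P'})$ for no other selected cluster $P'$. The expected size of $W$ is at least
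\[
p|W'|-p^2\sum_P4|P|/\delta=\delta|W'|/16 .
\]
By~\eqref{eq:large}, some selection has $|W|\ge Q^{-\theta}n$. For every selected $P$ we have $N^+(x_P)\cap W=N^-(y_P)\cap W=P\cap W$. This is the second outcome of the lemma.

\item \emph{The sets are sparse.} Let $Z$ be the set of tails of arcs of color $j$ in $W'$. We bound $|Z|$ using~\ref{m4}. Fix a triple $(\tau,\alpha,\beta)$, and consider the arcs $e\in\tau$ of color $j$ in $W'$ with $(\alpha_e,\beta_e)=(\alpha,\beta)$. They all have scale $|\alpha|$. So, if there are any, they lie inside a single set $W_s$, and $s\le|\alpha|/\Delta^2$. As $\tau$ is a biclique, their tails have a common out-neighbor in $W_s$. Hence they have at most $|\alpha|/\Delta^2$ distinct tails. By~\ref{m4}, every element of $Z$ is such a tail for triples of total weight at least $1$. Therefore
\[
|Z|\le\sum_{\tau,\alpha,\beta}z(\tau,\alpha,\beta)\,|\alpha|/\Delta^2\le n/\Delta\le\rho|V_{j-1}|,
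\]
where the last step uses~\eqref{eq:large}. We can take $V_j=W'\setminus Z$.\qedhere
\end{enumerate}
\end{proof}

\section{Bounding the norm}\label{sec:norm}

\subsection{One branching step}

By Lemma~\ref{lem:cost}, Lemma~\ref{lem:main} holds throughout $\C$ with the constant $\Delta=Q_0^C$.

\begin{lemma}\label{lem:step}
Let $G\in\C$ and $g\ge0$. If $\gamma_2(G[\alpha,\beta])\le g$ for every branch $(\alpha,\beta)$ of $G$, then $\gamma_2(G)\le2^{\Delta+1}g$.
\end{lemma}
\begin{proof}
Let $M$ be the $n\times n$ biadjacency matrix of a blow-up of $G$. A branch of the blow-up induces a blow-up of a branch of $G$, so its norm is at most $g$. Apply Lemma~\ref{lem:main} to the blow-up, and obtain $M'$ from $M$ by setting the deleted rows and columns to zero.

For nonempty $S\subseteq\Gamma$, let $M'_S$ agree with $M'$ on the rectangle $\bigcap_{(\alpha,\beta)\in S}\alpha\times\beta$ and vanish elsewhere. Then $\gamma_2(M'_S)\le g$. The branches cover the support of $M'$, so
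\[
M'=\sum_{\emptyset\ne S\subseteq\Gamma}(-1)^{|S|+1}M'_S .
\]
By~\ref{m1}, each undeleted row or column meets fewer than $2^\Delta$ of these rectangles. So $\gamma_2(M')\le2^\Delta g$ by~\ref{n2}.

The difference $M-M'$ is the sum of two submatrices of $M$, padded with zeros. One has at most $n/16$ rows and the other at most $n/16$ columns. Each has trace norm at most $\frac n4\gamma_2(G)$. Hence $\|M\|_\tr/n\le2^\Delta g+\gamma_2(G)/2$. Taking the supremum in~\eqref{eq:dual} and rearranging proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
The graph $\wt H_{t+1}$ contains an induced $H_t$. So a graph with none of the three listed subgraphs belongs to the class $\C$ defined with parameters $t+1$ and $d$. It therefore suffices to show that $\gamma_2$ is bounded on every class $\C$. We prove by induction on $j$ that there is a bound $g_j$ on the norm of the graphs in $\C$ with no induced $H_j$. We can take $g_1=0$.

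Let $G\in\C$ have no induced $H_{j+1}$. Let $(\alpha,\beta)$ be a branch of $G$, with $\beta\subseteq N_G(x)$, and let $F$ be the bipartite complement of $G[\alpha,\beta]$. Let $(\alpha',\beta')$ be a branch of $F$, with $\alpha'\subseteq N_F(y)$ for some $y\in\beta$. In $G$, the vertex $x$ is adjacent to $y$ and to all of $\beta'$, while $y$ has no neighbor in $\alpha'$.

Suppose that $G[\alpha',\beta']$ contains an induced $H_j$. By the symmetry of half-graphs, we may name its vertices so that $u_1,\dots,u_j\in\alpha'$. Adding $u_0=x$ and $v_0=y$ gives an induced $H_{j+1}$ in $G$, a contradiction. Hence $\gamma_2(G[\alpha',\beta'])\le g_j$, and $\gamma_2(F[\alpha',\beta'])\le g_j+1$ by~\ref{n1}.

Lemma~\ref{lem:step} for $F$ now gives $\gamma_2(G[\alpha,\beta])\le2^{\Delta+1}(g_j+1)+1$. Lemma~\ref{lem:step} for $G$ then gives
\[
\gamma_2(G)\le g_{j+1}\coloneqq2^{\Delta+1}\bigl(2^{\Delta+1}(g_j+1)+1\bigr).\qedhere
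\]
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
A Boolean matrix is \emph{blocky} if its support is a union of rectangles that share no rows or columns. An entry of a blocky matrix can be found with one Equality query. By~\cite{BGHJN}, a Boolean matrix of norm at most $g$ is a signed sum of $2^{O(g^6)}$ blocky matrices, so (ii) implies (i). A matrix computed with $c$ queries has norm at most $4^c$~\cite{HHH}, so (i) implies (ii). The lower bounds of~\cite{KP,BHT} quoted in the introduction, together with~\ref{n1}, show that (ii) implies (iii). Theorem~\ref{thm:main} shows that (iii) implies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
We use the well-known fact that a $C_4$-free bipartite graph of minimum degree at least $|T|$ contains the tree $T$ as an induced subgraph. To see it, embed $T$ one leaf at a time. When a leaf is to be attached to $u$, each embedded vertex on the other side rules out at most one neighbor of $u$, namely itself. Each further embedded vertex on the side of $u$ also rules out at most one, their common neighbor. So some neighbor of $u$ is available.

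Hence the graphs in question contain none of the subgraphs listed in Theorem~\ref{thm:main}, with $d=\max(|T_1|,|T_2|)$, and their norm is bounded. Constant Equality cost follows from Corollary~\ref{cor:equiv}. The randomized protocols and the labels follow from~\cite{HWZ}.
\end{proof}

\end{document}
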